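\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb S^2}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}

\begin{document}

\title[The cubic Schr\"odinger equation on the sphere]
{Sharp $L^p$ regularity for the cubic Schr\"odinger equation on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the cubic nonlinear Schr\"odinger equation on $\Sp$ for deterministic classes of data below the $H^{1/4}$ threshold of Burq, G\'erard and Tzvetkov. For $2\le p\le4$, there is a local flow, Lipschitz in $L^2$, on every ball of $W^{\alpha,p}(\Sp)$ if $\alpha>1/(2p)$, and on no ball if $\alpha<1/(2p)$. We also prove that, for every $s>0$, Picard iteration converges in a Banach space $\cB^s\subset H^s$ defined by testing against Gaussian beams. This gives a deterministic proof of the almost sure well-posedness theorem of Burq, Camps, Sun and Tzvetkov, and extends it to general randomizations.
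\end{abstract}

\maketitle

\section{Introduction}

Let $\Sp\subset\mathbb R^3$ be the round sphere, with its area normalized to one, and let $\Delta$ be its Laplace--Beltrami operator. We write $\mathscr H_k$ for the spherical harmonics of degree $k$, $\PP_k$ for the orthogonal projection onto $\mathscr H_k$, and $\lambda_k=k(k+1)$. Thus
$$
e^{it\Delta}f=\sum_{k\ge0}e^{-it\lambda_k}\PP_kf,\qquad t\in\T=\mathbb R/2\pi\mathbb Z .
$$
The space $W^{\alpha,p}$ is normed by $\|(1-\Delta)^{\alpha/2}f\|_p$, and $H^\alpha=W^{\alpha,2}$.

This paper concerns the Cauchy problem
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\mu|u|^2u,\qquad u(0)=f,\qquad \mu=\pm1 .
\end{equation}
A solution on $[-T,T]$ is a function in $C([-T,T];L^2)\cap L^4([-T,T]\times\Sp)$ that satisfies \eqref{nls} in the sense of distributions.

On the torus $\T^2$, Bourgain \cite{B93} proved local well-posedness in $H^\alpha$ for all $\alpha>0$, and $0$ is the exponent given by scaling. On $\Sp$ the situation is different. Burq, G\'erard and Tzvetkov \cite{BGT05} proved local well-posedness for $\alpha>1/4$, while for $0\le\alpha<1/4$ the flow is not uniformly continuous \cite{BGT02,Ba}. Takaoka \cite{Ta} reached the regularity $1/4$ in a space of modulation type. The instability comes from the harmonics $(x_1+ix_2)^k$, which concentrate on a great circle. They also force a loss of $1/8$ of a derivative in the $L^4$ Strichartz estimate \cite{BGT04}.

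Chen, Duong, Lee and Yan \cite{CDLY} discovered that the latter loss disappears if the data are measured in $L^4$:
\begin{equation}\label{cdly}
\|e^{it\Delta}f\|_{L^4(\T\times\Sp)}\le C\|f\|_{W^{\alpha,4}},\qquad\alpha>0 .
\end{equation}
Since $L^4$ is the natural space for the cubic equation, one may ask whether the threshold for \eqref{nls} drops as well. The bound \eqref{cdly} cannot simply be iterated, because $e^{it\Delta}$ does not preserve $W^{\alpha,4}$. Our first result finds the threshold.

\begin{thm}\label{T1}
Let $2\le p\le4$ and $\alpha>1/(2p)$. For every $R>0$ there are $T,C>0$ and a map $f\mapsto u$, from the ball $\|f\|_{W^{\alpha,p}}\le R$ to solutions of \eqref{nls} in $C([-T,T];H^{1/(2p)})$, such that $u$ is smooth when $f$ is smooth, and
\begin{equation}\label{lip}
\sup_{|t|\le T}\|u(t)-\tilde u(t)\|_2\le C\|f-\tilde f\|_2
\end{equation}
for all $f,\tilde f$ in the ball. If $0\le\alpha<1/(2p)$, no such map exists, for any $R$, $T$ and $C$.
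\end{thm}

Smooth solutions are unique, so \eqref{lip} determines the map. It is in this sense that our solutions are unique. The case $p=2$ is the known result. For $p=4$ the threshold is $1/8$, half of that in \cite{BGT05}.

The proof expands functions in Gaussian beams. For $\om\in\Sp$, choose a positive orthonormal frame $(\xi,\xi',\om)$, measurably in $\om$, and put $\zeta_\om=\xi+i\xi'$. Define
$$
\psi^k_\om(x)=\gamma_k(\zeta_\om\cdot x)^k,\qquad B_kf(\om)=(2k+1)^{1/2}\langle f,\psi^k_\om\rangle ,
$$
where $\gamma_k>0$ is chosen so that $\|\psi^k_\om\|_2=1$. The beam $\psi^k_\om\in\mathscr H_k$ lives near the great circle $\om^\perp$, and $\|B_kf\|_2=\|\PP_kf\|_2$. If $f\in L^p$, the measure $\sum_k|B_kf|^2\,d\om$ cannot put much mass on a small ball. This property is preserved by the linear flow, and we show that it is also preserved by the cubic term. The main tool is the invariance of $\int_{\Sp}$ under rotations through imaginary angles, which expresses conservation of angular momentum with exponential precision.

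In the second part of the paper we go down to the scaling exponent. Let $\cB^s$ be the Banach space with norm
$$
\|f\|_{\cB^s}^2=\sum_{k\ge0}(k+1)^{2s}\|B_kf\|_{L^\infty(\Sp)}^2 .
$$
Replacing $L^\infty$ by $L^2$ gives the $H^s$ norm, so $\cB^s\subset H^s$.

\begin{thm}\label{T2}
Let $s>0$. For every $R>0$ there is $T>0$ such that, whenever $\|f\|_{\cB^s}\le R$, the Picard iterates for \eqref{nls} converge in $C([-T,T];\cB^s)$ to a solution $u$. This solution is smooth when $f$ is smooth. The map $f\mapsto u$ is Lipschitz from the ball of $\cB^s$ to $C([-T,T];\cB^s)$, and satisfies \eqref{lip}.
\end{thm}

The space $\cB^s$ is large enough to contain typical functions of any Sobolev regularity above $s$.

\begin{cor}\label{C3}
Let $\{Y_{k,m}\}_{|m|\le k}$ be an orthonormal basis of $\mathscr H_k$ for each $k$, and let $f=\sum c_{k,m}Y_{k,m}\in H^\alpha$ with $0<\alpha\le2$. Assume one of the following:
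\begin{enumerate}
\item[(a)] $|c_{k,m}|^2\le C(2k+1)^{-1}\|\PP_kf\|_2^2$ for all $k,m$;
\item[(b)] $\|B_kY_{k,m}\|_\infty\le C_\ve(k+1)^\ve$ for all $k,m$ and all $\ve>0$.
\end{enumerate}
Let $g_{k,m}$ be independent random variables of mean zero, with $\sup_{k,m}\mathbb E|g_{k,m}|^q<\infty$ for every $q$, and put $f^g=\sum g_{k,m}c_{k,m}Y_{k,m}$. Then, almost surely, $f^g\in\cB^s$ for all $s<\alpha$, and there is $T>0$ such that the smooth solutions with data $\sum_{k\le j}\PP_kf^g$ converge, as $j\to\infty$, to a solution of \eqref{nls} in $C([-T,T];H^s)$ for all $s<\alpha$.

Condition {\rm(b)}, which puts no restriction on $f$, holds for almost every choice of bases with respect to the product of the Haar measures.
\end{cor}

For Gaussian variables and $c_{k,m}=(1+\lambda_k)^{-\sigma/2}$, $\sigma>1$, the convergence statement is due to Burq, Camps, Sun and Tzvetkov \cite{BCST}. The Picard iterates gain no regularity on the sphere \cite{BCLST}, and the proof in \cite{BCST} is a quasilinear scheme based on random averaging operators and the unitary invariance of Gaussian laws. Its authors remark that a semilinear approach of Fourier--Lebesgue type seems to fail on $\Sp$, and they ask about more general randomizations. Theorem~\ref{T2} provides a semilinear approach, and Corollary~\ref{C3} answers their question under (a) or (b).

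Several ingredients have antecedents. The beams are the spin coherent states \cite{Pe}, and the concentration of their invariant pairings on closed polygons appears in \cite{LS}. That concentration near geodesics governs $L^4$ and bilinear bounds for eigenfunctions is the theme of \cite{B09,So,BS,MSXY}. Our Lemma~\ref{bil} is a weighted form on $\Sp$ of the bilinear estimates in \cite{BGT05,MSXY}. Data in $L^p$-based spaces were used for the Euclidean Schr\"odinger equation in \cite{DSS}, and wave packet norms for nonlinear wave equations in \cite{RS}. The space $\cB^s$ is an analogue of the weighted $L^\infty$ spaces of entire functions used for the lowest Landau level equation \cite{GGT}. Random bases were used in \cite{BL}.

Our results are local in time and leave the endpoints open. The condition $\alpha\ge1/(2p)$ is necessary for every finite $p\ge2$, but for $p>4$ we obtain sufficiency only when $\alpha>1/8$. In particular, we do not know whether all H\"older continuous data are admissible.

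Section~2 contains the estimates for products of beams, a criterion for well-posedness, and the proof of Theorem~\ref{T1}. Theorem~\ref{T2} and Corollary~\ref{C3} are proved in Section~3.

\section{Proof of Theorem \ref{T1}}

We write $K=k+1$, $K_i=k_i+1$, and so on. The letters $N,N',N_i,M$ denote numbers in $\{1,2,4,\dots\}$, and
$$
I_N=\{k:N\le K<2N\},\qquad f_N=\sum_{k\in I_N}\PP_kf .
$$
Implicit constants may depend on the fixed exponents and on an arbitrarily small $\ve>0$.

Since $\gamma_k\approx K^{1/4}$ and $|\zeta_\om\cdot x|^2=1-(\om\cdot x)^2$, we have
\begin{equation}\label{gauss}
|\psi^k_\om(x)|\lesssim K^{1/4}e^{-K(\om\cdot x)^2/2}.
\end{equation}
The conjugate of $\psi^k_\om$ is a unimodular multiple of $\psi^k_{-\om}$. The adjoint of $B_k$ is
$$
S_kc=(2k+1)^{1/2}\int_{\Sp}c(\om)\psi^k_\om\,d\om .
$$
The operator $S_kB_k$ commutes with rotations, has range in $\mathscr H_k$, and has trace $2k+1$. By Schur's lemma, $S_kB_k=\PP_k$.

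The function $|\om\times\nu|$ satisfies the triangle inequality. For real $\Lambda\ge1$ put $d_\Lambda(\om,\nu)=\Lambda^{-1/2}+|\om\times\nu|$. For a family $c=(c_k)_{k\in I_N}$ of functions on $\Sp$ and $0\le a\le1$, define
$$
Q_c=\sum_{k\in I_N}|c_k|^2,\qquad
[c]_a^2=\sup_{\nu\in\Sp}\int_{\Sp}\frac{Q_c(\om)}{d_N(\om,\nu)^a}\,d\om .
$$
Note that $[c]_1\le N^{(1-a)/4}[c]_a$. We write $[f_N]_a$ when $c_k=B_kf$, so that $[f_N]_0=\|f_N\|_2$. We shall solve \eqref{nls} in the space $\cK^s_a\subset H^s$ with norm
$$
\|f\|_{\cK^s_a}^2=\sum_NN^{2s}[f_N]_a^2 .
$$

We begin with the action of imaginary rotations on beams, which we regard as polynomials on $\mathbb C^3$.

\begin{lemma}\label{rot}
Let $v\in\Sp$ and $|\tau|\le1$. There are a complex matrix $G$ and a diffeomorphism $\om\mapsto\om'$ of $\Sp$, with Jacobian $\approx1$, with the following properties. For every polynomial $F$,
$$
\int_{\Sp}F(Gx)\,dx=\int_{\Sp}F(x)\,dx .
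$$
Moreover, $\psi^k_\om(Gx)$ is a unimodular constant times $\varrho(\om)^k\psi^k_{\om'}(x)$, where
$$
\log\varrho(\om)=\tau\,\om\cdot v+O(\tau^2|\om\times v|^2),\qquad|\om'-\om|\lesssim|\tau|\,|\om\times v| .
$$
\end{lemma}

\begin{proof}
Take $v=(0,0,1)$. Let the transpose $G^t$ multiply $z_1\pm iz_2$ by $e^{\mp\tau}$ and fix $z_3$. This is a rotation about $v$ through an imaginary angle. The integral of the rotated polynomial is an entire function of the angle and is constant for real angles. This proves the first assertion.

Since $G^t$ commutes with real rotations about $v$, we may assume that $\om=(\sin\vartheta,0,\cos\vartheta)$ and $\zeta_\om=(\cos\vartheta,i,-\sin\vartheta)$. Then $G^t\zeta_\om=\varrho\,(\cos\vartheta',i,-\sin\vartheta')$, where
$$
\varrho\,(1\pm\cos\vartheta')=e^{\pm\tau}(1\pm\cos\vartheta).
$$
Thus $\varrho=\cosh\tau+\cos\vartheta\sinh\tau\approx1$, $\sin\vartheta'=\varrho^{-1}\sin\vartheta$, and $\tan(\vartheta'/2)=e^{-\tau}\tan(\vartheta/2)$. The map $\om\mapsto\om'$ is a dilation in stereographic coordinates. The two estimates follow from $\partial_\tau\log\varrho=\cos\vartheta'$ and $\partial_\tau\vartheta'=-\sin\vartheta'$.
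\end{proof}

Next we estimate the integral of four beams,
$$
I=I(\om_0,\om_1,\om_2,\om_3)=\int_{\Sp}\prod_{i=0}^3\psi^{k_i}_{\om_i}(x)\,dx .
$$
Given $x\in\Sp$, write $\om_i=h_ix+(1-h_i^2)^{1/2}e_i$, where $e_i$ is a unit vector in the plane $x^\perp$ with polar angle $\beta_i$. Then $d\om_i=dh_i\,d\beta_i/4\pi$. Put
$$
H=\sum_iK_ih_i^2,\qquad
\cR=\max_{v\perp x,\ |v|=1}\frac{|\sum_iK_ie_i\cdot v|}{(1+\sum_iK_i|e_i\times v|^2)^{1/2}} .
$$
The quantity $\cR$ depends only on the $K_i$ and the $\beta_i$. It measures how far the vectors $K_ie_i$ are from forming a closed quadrilateral.

\begin{lemma}\label{four}
We have
$$
|I|\lesssim(K_0K_1K_2K_3)^{1/4}\int_{\Sp}e^{-H/8}(1+\cR)^{-4}\,dx .
$$
\end{lemma}

\begin{proof}
Let $P=\sum K_i\om_i$ and $\sigma_v^2=1+\sum K_i|\om_i\times v|^2$. For a unit vector $v$, apply Lemma~\ref{rot} with $|\tau|=1/\sigma_v$ and $\tau P\cdot v\le0$. Then
$$
\prod_i\varrho(\om_i)^{k_i}\lesssim e^{-|P\cdot v|/\sigma_v},\qquad\sum_iK_i|\om_i'-\om_i|^2\lesssim1 .
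$$
Use \eqref{gauss} and $(\om'\cdot x)^2\ge\frac12(\om\cdot x)^2-|\om'-\om|^2$. We obtain
$$
|I|\lesssim E\,(K_0K_1K_2K_3)^{1/4}\int_{\Sp}e^{-H/4}\,dx,\qquad E=\inf_{|v|=1}e^{-|P\cdot v|/\sigma_v}.
$$
It remains to check that $E\lesssim(1+H)^4(1+\cR)^{-4}$ for each $x$. This is clear if $\cR\le2H$. Otherwise let $v\perp x$ attain the maximum defining $\cR$, and let $s_v\ge1$ be the denominator there. We have
$$
|P\cdot v|\ge\cR s_v-H\ge\cR s_v/2,\qquad\sigma_v^2\le s_v^2+H\le(1+H)s_v^2 .
$$
Hence $E\le\exp(-\frac12\cR(1+H)^{-1/2})$, which suffices.
\end{proof}

\begin{lemma}\label{plane}
Suppose that $K_0\ge K_1\ge K_2\ge K_3$, $K_0\le3K_1$ and $r\ge1$.
\begin{enumerate}
\item[(a)] The set of $(\beta_0,\dots,\beta_3)$ with $\cR\le r$ has measure $\lesssim r^3(K_0K_2)^{-1/2}\log(2K_2)$.
\item[(b)] Let $K_0=K_1$ and $K_2=K_3$, and fix $\beta_0,\beta_3$ with $|K_0e_0+K_3e_3|\ge K_0/2$. Then the set of $(\beta_1,\beta_2)$ with $\cR\le r$ has measure $\lesssim r^3(K_0K_2)^{-1/2}$.
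\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r\le K_0^{1/2}/20$, since otherwise both bounds are trivial. Put
$$
D=K_0e_0+K_3e_3,\quad D'=K_1e_1+K_2e_2,\quad\varphi=\beta_3-\beta_0,\quad\vartheta=\beta_2-\beta_1 .
$$
If $\cR\le r$, then $|D+D'|\le3rK_0^{1/2}$.

We first prove (a) when $K_3>K_0/2$. The Fourier transform of the uniform measure on the unit circle is $O((1+|\xi|)^{-1/2})$. Majorize the disc of radius $\rho\ge1$ by a nonnegative function with Fourier support in $|\xi|\le1/\rho$. This gives
$$
|\{|D+D'|\le\rho\}|\lesssim\rho^2\int_{|\xi|\le1}(1+K_0|\xi|)^{-2}\,d\xi\lesssim\rho^2K_0^{-2}\log(2K_0).
$$
Taking $\rho=3rK_0^{1/2}$ proves (a) in this case.

In all remaining cases $|D|\ge K_0/2$. Suppose that $\cR\le r$. Then $|D'|\approx K_0$, and the unit vectors $v=D/|D|$ and $v'=-D'/|D'|$ make an angle $O(rK_0^{-1/2})$. Changing $\beta_1$ with $\vartheta$ fixed rotates $D'$. So, for fixed $\beta_0,\varphi,\vartheta$,
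\begin{equation}\label{beta1}
\beta_1\ \text{lies in a set of measure}\ O(rK_0^{-1/2}).
\end{equation}
The bound on the angle also gives $(D+D')\cdot v=|D|-|D'|+O(r^2)$. Furthermore,
$$
|e_0\times v|=\frac{K_3|\sin\varphi|}{|D|},\qquad|e_3\times v|=\frac{K_0|\sin\varphi|}{|D|},
$$
and the analogous identities hold for $e_1,e_2,v'$. Therefore
$$
\sum_iK_i|e_i\times v|^2\lesssim K_3\sin^2\varphi+K_2\sin^2\vartheta+r^2 .
$$
Testing $\cR\le r$ with this $v$ bounds $\big||D|-|D'|\big|$. Now $|D|+|D'|\approx K_0$ and
$$
|D|^2-|D'|^2=2K_0(K_3\cos\varphi-A\cos\vartheta-b),
$$
where $A=K_1K_2/K_0\approx K_2$ and $b=(K_1^2+K_2^2-K_0^2-K_3^2)/(2K_0)$. We conclude that
\begin{equation}\label{conic}
|K_3\cos\varphi-A\cos\vartheta-b|\lesssim r^2\big(1+K_3^{1/2}|\sin\varphi|+K_2^{1/2}|\sin\vartheta|\big).
\end{equation}

We use the following elementary fact. If $y,y'\in[0,\pi]$, $\Lambda>0$ and $\rho\ge1$, then
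\begin{equation}\label{elem}
\Lambda|\cos y-\cos y'|\le\rho\big(1+\Lambda^{1/2}(\sin y+\sin y')\big)
\ \Longrightarrow\ |y-y'|\lesssim\rho\Lambda^{-1/2}.
\end{equation}
To see this, let $S=\sin\frac{y+y'}2$ and $d=\sin\frac{|y-y'|}2\le S$. The hypothesis gives $2\Lambda Sd\le\rho+2\rho\Lambda^{1/2}S$. So either $\Lambda d^2\le\rho$ or $d\le2\rho\Lambda^{-1/2}$.

In case (b) we have $A=K_2=K_3$ and $b=0$. By \eqref{conic} and \eqref{elem}, for fixed $\varphi$ the angle $\vartheta$ lies in a set of measure $O(r^2K_2^{-1/2})$. Together with \eqref{beta1}, this proves (b).

For (a), it suffices by \eqref{beta1} to show that the solutions $(\varphi,\vartheta)$ of \eqref{conic} form a set of measure $O(r^2K_2^{-1/2})$. Consider first those with $K_3^{1/2}|\sin\varphi|\le K_2^{1/2}|\sin\vartheta|$. For fixed $\varphi$, apply \eqref{elem} to two admissible values of $|\vartheta|$. It shows that $\vartheta$ lies in a set of measure $O(r^2K_2^{-1/2})$. For the other solutions, $|\sin\vartheta|\le(K_3/K_2)^{1/2}$, and for each such $\vartheta$ the same argument confines $\varphi$ to a set of measure $O(r^2K_3^{-1/2})$. The product of these two bounds is again $O(r^2K_2^{-1/2})$.
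\end{proof}

We call a function of the form
$$
U(t,x)=\sum_{k\in I_N}e^{\pm it\lambda_k}S_kc_k(x),
$$
with one sign for all $k$, a \emph{wave} of frequency $N$ with coefficients $c$. Its conjugate is also a wave, whose coefficients have moduli $|c_k(-\om)|$. This reflection does not affect $d_N$.

\begin{lemma}\label{bil}
If $k\ge j$, then
\begin{equation}\label{bil0}
\|S_kc\cdot S_jc'\|_2^2\lesssim\iint\frac{|c(\om)|^2|c'(\om')|^2}{d_J(\om,\om')}\,d\om\,d\om' .
\end{equation}
If $U,U'$ are waves of any frequencies $N,N'$ with coefficients $c,c'$, then
\begin{equation}\label{bil1}
\|UU'\|_{L^2(\T\times\Sp)}^2\lesssim N'^{\,\ve}\iint\frac{Q_c(\om)Q_{c'}(\om')}{d_{N'}(\om,\om')}\,d\om\,d\om'
\le N'^{\,\ve}[c]_0^2[c']_1^2 .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{bil0}, a finite partition of the sphere lets us assume that $c$ and $c'$ have supports of diameter at most $1/10$. After conjugating $S_jc'$ if necessary, we have $\om\cdot\om'\ge-1/5$ on the product of the supports. Expand the square and use $2yy'\le y^2+y'^2$. We are reduced to proving
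\begin{equation}\label{marg}
KJ\iint|I|\,d\om_1\,d\om_2\lesssim d_J(\om_0,\om_3)^{-1}\qquad\text{if }\om_0\cdot\om_3\ge-1/5,
\end{equation}
for the degrees $(k_0,k_1,k_2,k_3)=(k,k,j,j)$.

Fix $x$ and put $H'=Kh_0^2+Jh_3^2$. We claim that
$$
\iint(1+\cR)^{-4}\,d\beta_1\,d\beta_2\lesssim(1+H')(KJ)^{-1/2}.
$$
If $J\le K/2$, then $|Ke_0+Je_3|\ge K/2$. The same holds if $|h_0|,|h_3|\le1/10$, since then $e_0\cdot e_3\ge-1/2$. In these cases the claim follows from Lemma~\ref{plane}(b). In the remaining case $H'\gtrsim K$, and the claim is trivial.

Integration in $h_1,h_2$ gives a further factor $(KJ)^{-1/2}$. By Lemma~\ref{four}, the left side of \eqref{marg} is therefore
$$
\lesssim(KJ)^{1/2}\int_{\Sp}e^{-H'/16}\,dx .
$$
Use the coordinates $h=x\cdot\om_0$ and the longitude $\phi$ about $\om_0$, measured from $\om_3$. With $s_0=|\om_0\times\om_3|$, we have $s_0|\cos\phi|\le|x\cdot\om_3|+2|h|$. Hence $H'\gtrsim Kh^2+Js_0^2\cos^2\phi$, and the last integral is $O(K^{-1/2}(1+J^{1/2}s_0)^{-1})$. This proves \eqref{marg}.

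For \eqref{bil1} we may assume, by conjugation, that both waves have the same sign. We use the counting argument of \cite{BGT05}:
\begin{equation}\label{count}
\#\{(k,j)\in I_N\times I_{N'}:\lambda_k+\lambda_j=n\}\lesssim N'^{\,\ve}.
\end{equation}
Indeed, if $N\ge N'^2$, the condition $n-4N'^2\le\lambda_k\le n$ leaves $O(1)$ values of $k$. Otherwise $n\lesssim N'^4$, and we apply the divisor bound to $(2k+1)^2+(2j+1)^2=4n+2$. Now \eqref{bil1} follows from Parseval's identity in $t$, the Cauchy--Schwarz inequality, \eqref{count} and \eqref{bil0}.
\end{proof}

We turn to the cubic term. Define operators $\cN_n$, $n\in\mathbb Z$, by
$$
e^{-it\Delta}\big(e^{it\Delta}f^1\,\overline{e^{it\Delta}f^2}\,e^{it\Delta}f^3\big)
=\sum_ne^{int}\cN_n(f^1,f^2,f^3).
$$
Thus $\cN_n$ is the sum of $\PP_{k_0}(\PP_{k_1}f^1\,\overline{\PP_{k_2}f^2}\,\PP_{k_3}f^3)$ over
\begin{equation}\label{res}
\lambda_{k_0}-\lambda_{k_1}+\lambda_{k_2}-\lambda_{k_3}=n .
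\end{equation}
A term vanishes if one of the four degrees exceeds the sum of the other three. With $u_i=e^{it\Delta}f^i$,
\begin{equation}\label{dual}
\langle\cN_n(f^1,f^2,f^3),f^0\rangle=\frac1{2\pi}\int_{\T\times\Sp}e^{-int}\,\overline{u_0}\,u_1\,\overline{u_2}\,u_3\,dt\,dx .
\end{equation}
The next proposition is the heart of the proof of Theorem~\ref{T1}.

\begin{prop}\label{tri}
Let $0\le a\le1/2$, and let $f^i=f^i_{N_i}$ for $i=1,2,3$. Suppose that $\{l,i,j\}=\{1,2,3\}$ and $N_l\ge M=\max(N_i,N_j)$. Then, uniformly in $n$ and $N_0$,
$$
[\cN_n(f^1,f^2,f^3)_{N_0}]_a\lesssim M^\ve(N_iN_j)^{(1-a)/4}[f^1]_a[f^2]_a[f^3]_a .
$$
\end{prop}

\begin{proof}
Conjugates of waves are waves, so we may relabel and take $l=1$. Write $N=N_1$. We may assume that $N_0\le4N$, and then $d_N\le2d_{N_0}$.

Fix $\nu\in\Sp$. Let $U_i$, $0\le i\le3$, be waves of frequency $N_i$ with coefficients $c^i$, and put $\kappa_i=N_i^{(1-a)/4}[c^i]_a$. By duality and \eqref{dual}, it suffices to prove
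\begin{equation}\label{goal}
|\Gamma|\lesssim M^\ve\kappa_2\kappa_3,\qquad\Gamma=\int_{\T\times\Sp}e^{-int}U_0U_1U_2U_3,
\end{equation}
under the normalization
$$
\int Q_{c^0}\,d_N(\om,\nu)^{a}\,d\om\le1,\qquad\int Q_{c^1}\,d_N(\om,\nu)^{-a}\,d\om\le1 .
$$
The Cauchy--Schwarz inequality and \eqref{bil1} give the basic bound
\begin{equation}\label{basic}
|\Gamma|\lesssim M^\ve[c^0]_0[c^1]_0[c^2]_1[c^3]_1\le M^\ve[c^0]_0[c^1]_0\,\kappa_2\kappa_3 .
\end{equation}
This settles $a=0$, so let $a>0$.

For $\theta\in\{N^{-1/2},2N^{-1/2},4N^{-1/2},\dots\}$, let $A_\theta=\{\om:\theta\le d_N(\om,\nu)<2\theta\}$. Let $\Gamma(\theta_0,\theta_1)$ be the integral obtained by restricting $c^0$ to $A_{\theta_0}$ and $c^1$ to $A_{\theta_1}$. Let $q_0(\theta_0)$ and $q_1(\theta_1)$ be the norms $[\,\cdot\,]_0$ of these restrictions. The sequences $\theta^{a/2}q_0(\theta)$ and $\theta^{-a/2}q_1(\theta)$ are bounded in $\ell^2$. By \eqref{basic} and Schur's test, the terms with $\theta_1\le400\theta_0$ satisfy \eqref{goal} after summation.

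Now let $\theta_1>400\theta_0$, and put $L=N^{1/2}\theta_1>400$. We claim that
\begin{equation}\label{claim}
|\Gamma(\theta_0,\theta_1)|\lesssim M^\ve\kappa_2\kappa_3\,q_0(\theta_0)q_1(\theta_1)
\big(L^{-(1-a)/2}\mathbf 1_{L\le100M}+e^{-L/3}\big).
\end{equation}
This will finish the proof. Indeed, $q_0(\theta_0)q_1(\theta_1)\lesssim(\theta_1/\theta_0)^{a/2}\le L^{a/2}$, and there are $O(\log L)$ choices of $\theta_0$ for each $L$. Since $a\le1-a$, summing \eqref{claim} costs only $\log^2(2M)$.

To prove \eqref{claim}, split $c^2$ and $c^3$ into a \emph{far} part, on which
$$
N_i|\om\times\nu|\ge N\theta_1/100,
$$
and the complementary \emph{near} part. A far part is empty unless $L\le100M$.

Suppose that one factor, say $c^2$, is far. For $\om_0\in A_{\theta_0}$ and $\om_2$ in the support of $c^2$, we have $|\om_0\times\nu|\le\theta_1/200\le\frac12|\om_2\times\nu|$. Hence
$$
|\om_0\times\om_2|\ge\tfrac12|\om_2\times\nu|\gtrsim N\theta_1/N_2\ge LN_2^{-1/2}.
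$$
On these supports, therefore, $d_{N_2}^{-1}\lesssim(N_2^{1/2}/L)^{1-a}d_{N_2}^{-a}$. The first inequality in \eqref{bil1} gives
$$
\|U_0U_2\|_2\lesssim M^\ve L^{-(1-a)/2}q_0(\theta_0)\kappa_2 .
$$
Combining this with $\|U_1U_3\|_2\lesssim M^\ve q_1(\theta_1)\kappa_3$ gives the first term of \eqref{claim}.

Suppose that both factors are near. On $A_{\theta_1}$ we have $|\om\times\nu|\ge0.99\,\theta_1$. After splitting $c^1$ into four pieces, we may thus assume that $\om\cdot v\le-\theta_1/2$ on its support, for a fixed unit vector $v\perp\nu$. Apply Lemma~\ref{rot} with this $v$ and $\tau=N^{-1/2}$. For the degrees that occur,
$$
\varrho(\om)^k\lesssim\exp(KN^{-1/2}\om\cdot v).
$$
Since $|\om\cdot v|\le|\om\times\nu|$, the right side is at most $e^{L/25}$ on the support of $c^0$, at most $e^{-L/2}$ on that of $c^1$, and at most $e^{L/50}$ on those of $c^2$ and $c^3$.

Replacing $x$ by $Gx$ in all four waves does not change the integral. The function $U_i(t,Gx)$ is again a wave, with coefficients satisfying
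$$
|\tilde c^i_k(\om')|\lesssim\varrho(\om)^k|c^i_k(\om)| .
$$
The displacement $|\om'-\om|$ is $O(N^{-1/2})$. For $i=2,3$ we have $N_i\le N$, so it changes $d_{N_i}$ by at most a constant factor. Applying \eqref{basic} to the new waves, we gain the factor $\exp(L/25-L/2+L/25)\le e^{-L/3}$. This proves \eqref{claim}.
\end{proof}

The following criterion turns such estimates into solutions. It will be used again in Section~3.

\begin{prop}\label{lwp}
Let $Y$ be a Banach space of functions with $\|f\|_Y^2=\sum_N\|f_N\|_Y^2$, containing every $\mathscr H_k$, on which $e^{it\Delta}$ is isometric. Suppose that, for some $0<\eta\le1$,
\begin{enumerate}
\item[(A)] $[f_N]_1\lesssim N^{-2\eta}\|f_N\|_Y$;
\item[(B)] $\sum_{k\in I_N}\|\PP_kf\|_Y\lesssim N^{3/4}\|f_N\|_Y$;
\item[(C)] $\|\cN_n(f^1_{N_1},f^2_{N_2},f^3_{N_3})_{N_0}\|_Y\lesssim M^{-\eta}\prod_i\|f^i_{N_i}\|_Y$, uniformly in $n$ and $N_0$, where $M$ is the median of $N_1,N_2,N_3$.
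\end{enumerate}
Then Theorem~\ref{T2} holds with $Y$ in place of $\cB^s$. With the same $T$, one also has $\sup_{|t|\le T}\|u(t)\|_{H^r}\lesssim\|f\|_{H^r}$ for $0\le r\le2$.
\end{prop}

\begin{proof}
\emph{Step 1: a single value of $n$.} Let $f^i=f^i_{N_i}$. Fix $l\in\{1,2,3\}$, put $N=N_l$, and let $M$ be the larger of the other two frequencies. Let $E$ be either $L^2$ or $Y$, and in the second case assume that $N\ge M$. Normalize $\|f^l\|_E=1$ and $\|f^i\|_Y=1$ for $i\ne l$. Then
\begin{equation}\label{an}
a_n:=\|\cN_n(f^1,f^2,f^3)_{N_0}\|_E\lesssim M^{-\eta}.
\end{equation}
For $E=Y$ this is (C). For $E=L^2$ it follows from \eqref{dual}, \eqref{bil1} and (A), by pairing $u_0$ and $u_l$ each with one of the other two factors.

\emph{Step 2: summation in $n$.} Put $\delta=\eta/100$, $\delta'=4\delta/3$ and $\langle m\rangle=1+|m|$. We claim that
\begin{equation}\label{sumn}
\sum_n\langle n+m\rangle^{\delta'-1}a_n\lesssim M^{-\eta/2}\langle m\rangle^\delta,\qquad m\in\mathbb Z .
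\end{equation}
If $f^l$ is replaced by $\PP_kf^l$, only $O(M^3)$ values of $n$ contribute, because $|k_0-k|\le4M$. Property (B) also holds for $L^2$. Hence \eqref{an}, applied to each $\PP_kf^l$, gives
$$
\sum_na_n\lesssim M^3N^{3/4}.
$$
Split the sum in \eqref{sumn} at $|n+m|=M^4N^{3/4}$. The two bounds on $a_n$ show that it is $O(M^{-\eta+4\delta'}N^\delta)$. This proves \eqref{sumn} if $N\le2|m|$ or $N\le100M^{20}$.

In the remaining case, \eqref{res} shows that $a_n=0$ unless $|n|\le4M^2$ or $|n|\ge N$. The first alternative occurs when $l\ne2$ and $k_0=k_l$. These terms contribute $O(M^{-\eta+2\delta'})$. For the others $|n+m|\ge N/2$, so they contribute $O(N^{\delta'-1}M^3N^{3/4})=O(M^{-1})$. This proves \eqref{sumn}.

\emph{Step 3: the Duhamel term.} For $v(t)=\sum_me^{imt}\hat v(m)$, define
$$
\|v\|_{Z(E)}^2=\sum_N\Big(\sum_m\langle m\rangle^\delta\|\hat v(m)_N\|_E\Big)^2 .
$$
Then $Z(E)\subset C(\T;E)$. By \eqref{bil1} and (A), we also have
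\begin{equation}\label{L4}
\|e^{it\Delta}v(t)\|_{L^4(\T\times\Sp)}\lesssim\|v\|_{Z(Y)}.
\end{equation}
Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For $0<T\le1$, let $\phi_n$ be the $2\pi$-periodic function that equals $\chi(t/T)\int_0^te^{int'}dt'$ on $[-\pi,\pi]$. Then
\begin{equation}\label{phi}
\sum_m\langle m\rangle^\delta|\hat\phi_n(m)|\lesssim\min(T,\langle n\rangle^{-1})^{1-\delta}\le T^{\delta/3}\langle n\rangle^{\delta'-1}.
\end{equation}
Indeed, for $|n|\le1/T$ the function $\phi_n/T$ is a uniformly smooth bump at scale $T$. For $|n|>1/T$ we use $\phi_n=\chi(t/T)(e^{int}-1)/(in)$.

Define
$$
\cD(v^1,v^2,v^3)=\sum_{n,m_1,m_2,m_3}\phi_{n+m_1-m_2+m_3}(t)\,\cN_n\big(\hat v^1(m_1),\hat v^2(m_2),\hat v^3(m_3)\big).
$$
For inputs localized at frequencies $N_i$ as in Step 1, \eqref{sumn} and \eqref{phi} give
$$
\|\cD(v^1,v^2,v^3)_{N_0}\|_{Z(E)}\lesssim T^{\delta/3}M^{-\eta/2}\|v^l\|_{Z(E)}\prod_{i\ne l}\|v^i\|_{Z(Y)}.
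$$
The left side vanishes unless $N_0\approx N$ or $N_0,N\lesssim M$. So the factor $M^{-\eta/2}$ allows us to sum over all frequencies. We obtain
\begin{align}
\|\cD(v^1,v^2,v^3)\|_{Z(Y)}&\lesssim T^{\delta/3}\prod_i\|v^i\|_{Z(Y)},\label{D1}\\
\|\cD(v^1,v^2,v^3)\|_{Z(L^2)}&\lesssim T^{\delta/3}\|v^l\|_{Z(L^2)}\prod_{i\ne l}\|v^i\|_{Z(Y)},\qquad l=1,2,3,\label{D2}\\
\|\cD(v,v,v)\|_{Z(H^r)}&\lesssim T^{\delta/3}\|v\|_{Z(H^r)}\|v\|_{Z(Y)}^2,\qquad0\le r\le2 .\label{D3}
\end{align}
For \eqref{D1} and \eqref{D3}, we choose $l$ in each term so that $N_l$ is the largest input frequency. For \eqref{D3} we then use $E=L^2$ and $N_0\lesssim N_l$.

\emph{Step 4: the fixed point.} Let $u=e^{it\Delta}v$. For $|t|\le T$,
$$
\cD(v,v,v)(t)=\int_0^te^{-it'\Delta}(|u|^2u)(t')\,dt' .
$$
This is immediate for $v$ of bounded frequency, and follows in general from \eqref{L4} and \eqref{D1}. If $T^{\delta/3}R^2$ is small and $\|f\|_Y\le R$, then \eqref{D1} shows that
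$$
v\mapsto f-i\mu\cD(v,v,v)
$$
is a contraction on the ball of radius $2R$ in $Z(Y)$. Its fixed point is a Lipschitz function of $f$ and gives a solution on $[-T,T]$. On this interval, its iterates are the Picard iterates.

Applying \eqref{D2} to the difference of two fixed points gives \eqref{lip}. By \eqref{D3}, the iterates, and hence their limit, are $O(\|f\|_{H^r})$ in $Z(H^r)$. In particular, smooth data give $u\in C([-T,T];H^2)$. Since $H^2\subset L^\infty$, the usual energy estimates show that such a solution is unique and smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}, sufficiency]
Let $a=1-2/p\in[0,1/2]$, so that $(1-a)/4=1/(2p)$. Choose $s$ with $1/(2p)<s<\alpha$. We apply Proposition~\ref{lwp} to $Y=\cK^s_a$, with $2\eta=\min(1,s-1/(2p))$.

Property (A) follows from $[f_N]_1\le N^{(1-a)/4}[f_N]_a$. Property (B) follows from $[\PP_kf]_a\le N^{1/8}\|\PP_kf\|_2$ and the Cauchy--Schwarz inequality. Property (C) follows from Proposition~\ref{tri}, since $N_0\lesssim N_l$. It only remains to show that $W^{\alpha,p}\subset\cK^s_a$.

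Let $g=(1-\Delta)^{\alpha/2}f$, so that $|B_kf|\approx N^{-\alpha}|B_kg|$ for $k\in I_N$. Fix $\nu$ and $\theta\ge N^{-1/2}$. Define $A_\theta$ as above, and let
$$
\Omega=\{x:|x\cdot\nu|\le4N^\ve\theta\}.
$$
If $\om\in A_\theta$ and $x\notin\Omega$, then $|\om\cdot x|\ge N^{\ve-1/2}$. By \eqref{gauss}, $\psi^k_\om(x)$ is then rapidly decreasing in $N$. Therefore
$$
\sum_{k\in I_N}\int_{A_\theta}|B_kg|^2\,d\om\lesssim\|g\mathbf 1_\Omega\|_2^2+N^{-1}\|g\|_1^2\lesssim(N^\ve\theta)^a\|g\|_p^2,
$$
by H\"older's inequality. Summing over the $O(\log2N)$ dyadic values of $\theta$, we get $[f_N]_a\lesssim N^{\ve-\alpha}\|f\|_{W^{\alpha,p}}$. This gives the embedding.
\end{proof}

The necessity part of Theorem~\ref{T1} is contained in the next proposition. The argument is that of \cite{BGT02}, with the amplitude chosen differently.

\begin{prop}
Let $2\le p<\infty$, $0\le\alpha<1/(2p)$ and $R,T>0$. Suppose that all smooth data with $\|f\|_{W^{\alpha,p}}\le R$ have smooth solutions on $[-T,T]$. Then \eqref{lip} does not hold for these solutions with any constant $C$.
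\end{prop}

\begin{proof}
Fix $0<\ve<\min(1/10,\,1/(2p)-\alpha)$. For large $k$, let $\psi=\gamma_k(x_1+ix_2)^k$ and $f=A\psi$, with $A\approx k^{-1/4+\ve}$. Since $\|\psi\|_p\approx k^{1/4-1/(2p)}$, the $W^{\alpha,p}$ norm of $f$ tends to zero.

By uniqueness, $u$ transforms like $\psi$ under rotations about the $x_3$-axis. Thus $u=z(t)\psi+w$, where $w$ contains only degrees $j>k$. Put
$$
\mathcal E=\sum_{j>k}(\lambda_j-\lambda_k)\|\PP_jw\|_2^2 .
$$
By \eqref{bil0}, $\|\PP_jw\|_4\lesssim j^{1/8}\|\PP_jw\|_2$. Hence
$$
\|w\|_4^2\lesssim\mathcal E\sum_{j>k}\frac{j^{1/4}}{\lambda_j-\lambda_k}\lesssim k^{-1/2}\mathcal E .
$$
Conservation of mass and energy shows that $\mathcal E+\frac\mu2\|u\|_4^4$ is constant and that $|z|\le A$. So $\mathcal E\lesssim A^4k^{1/2}+k^{-1}\mathcal E^2$. As $\mathcal E(0)=0$, continuity gives $\mathcal E\lesssim A^4k^{1/2}$. It follows that
$$
\|w\|_4\lesssim A^2,\qquad A^2-|z|^2=\|w\|_2^2\lesssim A^4k^{-1/2}.
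$$
Pairing the equation with $\psi$, we find
$$
i\dot z=(\lambda_k+\mu A^2\|\psi\|_4^4)z+O(k^{3/8}A^4).
$$
Since $k^{3/8}A^3\to0$,
$$
z(t)=A\exp\big(-it(\lambda_k+\mu A^2\|\psi\|_4^4)\big)+o(A)\qquad(|t|\le T).
$$
Now compare the amplitudes $A$ and $\tilde A=(1+k^{-\ve})A$. Their phase speeds differ by $\approx k^\ve$. So $\|u(t)-\tilde u(t)\|_2\ge A$ at some time $t\approx k^{-\ve}$, whereas $\|f-\tilde f\|_2=k^{-\ve}A$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

The key point is that the integral of four beams passes Schur's test with only a logarithmic loss, and that this loss involves only the third largest degree.

\begin{lemma}\label{schur}
Let $K_*$ be the third largest of $K_0,K_1,K_2,K_3$. For every $\om_0$,
$$
(K_0K_1K_2K_3)^{1/2}\iiint|I|\,d\om_1\,d\om_2\,d\om_3\lesssim\log(2K_*).
$$
Consequently, for $f^i\in\mathscr H_{k_i}$,
\begin{equation}\label{alg}
\|B_{k_0}(f^1\overline{f^2}f^3)\|_\infty\lesssim\log(2K_*)\prod_{i=1}^3\|B_{k_i}f^i\|_\infty .
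\end{equation}
\end{lemma}

\begin{proof}
By rotation invariance the left side does not depend on $\om_0$, so we may also integrate in $\om_0$. The resulting expression is symmetric in the four degrees. Order them so that $K_0\ge K_1\ge K_2\ge K_3$. We may assume that $K_0\le3K_1$, since otherwise $I=0$.

Apply Lemma~\ref{four} and fix $x$. Integration in the $h_i$ gives $(K_0K_1K_2K_3)^{-1/2}$. By Lemma~\ref{plane}(a), integration in the $\beta_i$ gives $(K_0K_2)^{-1/2}\log(2K_2)$. Our expression is therefore
$$
\lesssim(K_0K_1K_2K_3)^{1/4}(K_0K_2)^{-1/2}\log(2K_2)\le\log(2K_2).
$$
To obtain \eqref{alg}, write $f^i=S_{k_i}B_{k_i}f^i$ and take absolute values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We apply Proposition~\ref{lwp} to $Y=\cB^s$, with $2\eta=\min(1,s)$. Property (A) holds because $|\om\times\nu|^{-1}$ is integrable in $\om$. Property (B) is the Cauchy--Schwarz inequality.

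For (C), let $f^i=f^i_{N_i}$ and $b^i_k=\|B_kf^i\|_\infty$. Let $N_l$ be the largest input frequency and $M$ the larger of the other two, $N_i$ and $N_j$. In every term of $\cN_n$ we have $K_*\le2M$. Let $b^0$ be a nonnegative sequence on $I_{N_0}$. By \eqref{alg},
$$
\sum_{k_0}b^0_{k_0}\|B_{k_0}\cN_n(f^1,f^2,f^3)\|_\infty\lesssim\log(2M)\sum b^0_{k_0}b^1_{k_1}b^2_{k_2}b^3_{k_3},
$$
where the last sum runs over the solutions of \eqref{res}. Put $F_h(t)=\sum_kb^h_ke^{it\lambda_k}$ for $0\le h\le3$. That sum is at most
$$
\int_\T|F_0F_1F_2F_3|\,dt\le\|F_0F_i\|_{L^2(\T)}\|F_lF_j\|_{L^2(\T)}\lesssim M^\ve\prod_{h=0}^3\|b^h\|_{\ell^2},
$$
by \eqref{count}. Take the supremum over $\|b^0\|_{\ell^2}\le1$ and multiply by $N_0^s\lesssim N_l^s$. We obtain (C) with the factor $M^{\ve-s}\log(2M)\lesssim M^{-\eta}$.
\end{proof}

We finish with the application to random data.

\begin{proof}[Proof of Corollary~\ref{C3}]
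For $F\in\mathscr H_k$, the function $|B_kF|^2$, lifted to $SO(3)$, is a matrix coefficient of $\mathscr H_k\otimes\overline{\mathscr H_k}$. It is therefore a polynomial of degree at most $2k$ on $\Sp$. Nikolskii's inequality $\|P\|_\infty\lesssim K^{2/r}\|P\|_r$, valid for such polynomials and $r\ge1$, gives
\begin{equation}\label{nik}
\|B_kF\|_\infty\lesssim K^{2/q}\|B_kF\|_q,\qquad q\ge2 .
\end{equation}

For every $\om$ we have $\sum_m|B_kY_{k,m}(\om)|^2=2k+1$. Hence either (a) or (b) implies
$$
\sum_m|c_{k,m}|^2|B_kY_{k,m}(\om)|^2\lesssim K^\ve\|\PP_kf\|_2^2 .
$$
By the Marcinkiewicz--Zygmund and Minkowski inequalities,
$$
\big(\mathbb E|B_kf^g(\om)|^q\big)^{2/q}\lesssim K^\ve\|\PP_kf\|_2^2 .
$$
Integrating in $\om$ and using \eqref{nik}, we get
$$
\mathbb E\|B_kf^g\|_\infty^2\lesssim K^{\ve+4/q}\|\PP_kf\|_2^2 .
$$
Since $q$ and $\ve$ are arbitrary, $f^g\in\cB^s$ almost surely for all $s<\alpha$. Also $f^g\in H^\alpha$ almost surely, because $\mathbb E\|f^g\|_{H^\alpha}^2<\infty$.

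The truncations of $f^g$ converge to $f^g$ in $\cB^{\alpha/2}$ and have no larger norm. By Theorem~\ref{T2}, the corresponding solutions converge in $C([-T,T];L^2)$ to a solution, with $T$ depending only on $\alpha$ and $\|f^g\|_{\cB^{\alpha/2}}$. By Proposition~\ref{lwp} they are bounded in $H^\alpha$. Interpolation gives convergence in $C([-T,T];H^s)$ for every $s<\alpha$.

Finally, each vector $Y_{k,m}$ of a Haar distributed basis is uniformly distributed on the unit sphere of $\mathscr H_k$, which has complex dimension $2k+1$. So $\mathbb E|B_kY_{k,m}(\om)|^q\le C_q$. By \eqref{nik}, the probability that $\|B_kY_{k,m}\|_\infty>K^\ve$ is $O(K^{2-\ve q})$. For large $q$ this is summable in $(k,m)$, and the Borel--Cantelli lemma gives (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} V. Banica, On the nonlinear Schr\"odinger dynamics on $\mathbb S^2$, \emph{J. Math. Pures Appl.} 83 (2004), 77--98.

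\bibitem{BS} M. D. Blair and C. D. Sogge, Refined and microlocal Kakeya--Nikodym bounds for eigenfunctions in two dimensions, \emph{Anal. PDE} 8 (2015), 747--764.

\bibitem{B93} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I, \emph{Geom. Funct. Anal.} 3 (1993), 107--156.

\bibitem{B09} J. Bourgain, Geodesic restrictions and $L^p$-estimates for eigenfunctions of Riemannian surfaces, in \emph{Linear and Complex Analysis}, Amer. Math. Soc. Transl. Ser. 2, vol. 226, 2009, 27--35.

\bibitem{BCLST} N. Burq, N. Camps, M. Latocca, C. Sun and N. Tzvetkov, The second Picard iteration of NLS on the $2d$ sphere does not regularize Gaussian random initial data, arXiv:2404.18241.

\bibitem{BCST} N. Burq, N. Camps, C. Sun and N. Tzvetkov, Probabilistic well-posedness for the nonlinear Schr\"odinger equation on the $2d$ sphere I: positive regularities, arXiv:2404.18229.

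\bibitem{BGT02} N. Burq, P. G\'erard and N. Tzvetkov, An instability property of the nonlinear Schr\"odinger equation on $S^d$, \emph{Math. Res. Lett.} 9 (2002), 323--335.

\bibitem{BGT04} N. Burq, P. G\'erard and N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, \emph{Amer. J. Math.} 126 (2004), 569--605.

\bibitem{BGT05} N. Burq, P. G\'erard and N. Tzvetkov, Bilinear eigenfunction estimates and the nonlinear Schr\"odinger equation on surfaces, \emph{Invent. Math.} 159 (2005), 187--223.

\bibitem{BL} N. Burq and G. Lebeau, Injections de Sobolev probabilistes et applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013), 917--962.

\bibitem{CDLY} X. Chen, X. T. Duong, S. Lee and L. Yan, A sharp regularity estimate for the Schr\"odinger propagator on the sphere, \emph{J. Math. Pures Appl.} 163 (2022), 433--449.

\bibitem{DSS} B. Dodson, A. Soffer and T. Spencer, Global well-posedness for the cubic nonlinear Schr\"odinger equation with initial data lying in $L^p$-based Sobolev spaces, arXiv:2012.14355.

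\bibitem{GGT} P. G\'erard, P. Germain and L. Thomann, On the cubic lowest Landau level equation, \emph{Arch. Ration. Mech. Anal.} 231 (2019), 1073--1128.

\bibitem{LS} E. R. Livine and S. Speziale, New spinfoam vertex for quantum gravity, \emph{Phys. Rev. D} 76 (2007), 084028.

\bibitem{MSXY} C. Miao, C. D. Sogge, Y. Xi and J. Yang, Bilinear Kakeya--Nikodym averages of eigenfunctions on compact Riemannian surfaces, arXiv:1602.06936.

\bibitem{Pe} A. Perelomov, \emph{Generalized Coherent States and Their Applications}, Springer, 1986.

\bibitem{RS} J. Rozendaal and R. Schippa, Nonlinear wave equations with slowly decaying initial data, \emph{J. Differential Equations} 350 (2023), 152--188.

\bibitem{So} C. D. Sogge, Kakeya--Nikodym averages and $L^p$-norms of eigenfunctions, \emph{Tohoku Math. J.} 63 (2011), 519--538.

\bibitem{Ta} H. Takaoka, Local well-posedness of the nonlinear Schr\"odinger equations on the sphere for data in modulation spaces, arXiv:1502.04283.

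\end{thebibliography}

\end{document}
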